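\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title[Three-dimensional needle crystals]{Needle crystals in the three-dimensional Stefan problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study steadily growing crystals near the Ivantsov paraboloid in the three-dimensional two-phase Stefan problem with anisotropic surface tension, at any undercooling below one. For a generic axisymmetric surface energy, such needle crystals exist for an infinite discrete set of velocities. For a generic weakly anisotropic surface energy with cubic symmetry there are none, although the equations can be solved to every order in the surface tension. The proofs combine a subelliptic energy estimate with orthogonality conditions localized at the tip.
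\end{abstract}
\maketitle

\section{Introduction}

We ask whether a crystal can grow at constant speed into an undercooled melt, and which speeds are possible. This is the basic existence question in the theory of dendrites.

Let the surface $\Gamma(t)\subset\R^3$ separate a solid from a liquid. Let $\nu$ be the unit normal pointing into the liquid and $V_\Gamma$ the normal velocity. A \emph{surface energy} is a smooth positive function $\gamma$ on $\mathbb S^2$ whose $1$-homogeneous extension has $D^2\gamma(\nu)>0$ on $\nu^\perp$. The associated mean curvature is $H_\gamma=\operatorname{div}_\Gamma D\gamma(\nu)$. The two-phase Stefan problem with surface tension $\sigma>0$ is
\be
\partial_tv=\Delta v\ \text{ off }\Gamma(t),\qquad v=-\sigma H_\gamma\ \text{ and }\ V_\Gamma=-[\partial_\nu v]\ \text{ on }\Gamma(t),
\ee
where $[\cdot]$ is the liquid value minus the solid value. Far ahead of the crystal the temperature is $-\Theta$. Throughout, the undercooling $\Theta\in(0,1)$ is fixed but arbitrary.

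For a wave $v=u\big(\frac V2(x-Vt\mathbf e_3)\big)$ with velocity $V>0$, put $\eps=\sigma V/2$. We seek a surface $\Gamma$ and a bounded continuous function $u$ with
\be\label{heat}
\Delta u+2\partial_3u=0\ \text{ off }\Gamma,\qquad [\partial_\nu u]=-2\nu_3,\qquad u\to-\Theta\ \text{ as }x_3\to+\infty,
\ee
\be\label{GT}
u=-\eps H_\gamma\quad\text{on }\Gamma .
\ee
We use the paraboloidal coordinates
\[
(x_1,x_2)=\eta\xi,\qquad x_3=\tfrac12(\eta^2-|\xi|^2),\qquad \xi\in\R^2,\quad\eta>0 .
\]
Let $a>0$ be the solution of $\Theta=2a^2e^{a^2}\int_a^\infty e^{-\eta^2}\eta^{-1}d\eta$. When $\eps=0$, the \emph{Ivantsov paraboloid} $\{\eta=a\}$ solves \eqref{heat}--\eqref{GT}. Its temperature $u_0(\eta)$ vanishes for $\eta\le a$, and $u_0'=-2a^2\eta^{-1}e^{a^2-\eta^2}$ for $\eta>a$. Without surface tension every velocity is therefore possible.

A \emph{needle crystal with profile $\zeta$} is a solution of \eqref{heat}--\eqref{GT} with
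\[
\Gamma=\{\eta=a+\zeta(\xi)\},\qquad\zeta(0)=0 .
\]
The last condition removes vertical translations. With $T=\xi\cdot\nabla$ and $\Omega=\xi_1\partial_2-\xi_2\partial_1$, we measure the distance to the paraboloid by
\[
\|\zeta\|_*^2=\sum_{2i+j+|\iota|\le18}\int_{\R^2}|T^i\Omega^j\partial^\iota\zeta|^2(1+|\xi|^2)^{-\beta}d\xi .
\]
The exponent $\beta\in(0,\frac14]$ depends only on $\Theta$ and is fixed in \eqref{beta}. Our main results are the following.

\begin{theorem}[Existence and selection]\label{th:ex}
Fix $\sigma>0$. Let $\A$ be the set of surface energies invariant under rotations about the $x_3$-axis, with the $C^\infty$ topology. For every $\gamma$ in a residual subset of $\A$ there is $r>0$ such that the needle crystals with radial profile and $\|\zeta\|_*\le r$ form an infinite sequence, with velocities
\[
V_1>V_2>\dots,\qquad V_j\to0 .
\]
These crystals are smooth and strictly convex, and $\|\zeta_j\|_*\le CV_j$. Moreover, for each $j$, every $\gamma$ in an open dense subset of $\A$ admits at least $j$ needle crystals.
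\end{theorem}

A Borel subset of a Fr\'echet space is \emph{shy} if some compactly supported probability measure vanishes on all its translates; subsets of such sets are also called shy. This is the usual notion of measure zero in infinite dimensions, and it is preserved by countable unions \cite{HSY}.

\begin{theorem}[Nonexistence]\label{th:non}
There is $\delta_0=\delta_0(\Theta)>0$ with the following property. Let $\mathcal H$ be a separable Fr\'echet space, continuously embedded in $C^\infty(\mathbb S^2)$, of functions invariant under the symmetries of the cube $[-1,1]^3$. Assume that $\mathcal H$ contains all invariant polynomials. Then there is a meagre and shy set $\mathcal E\subset\mathcal H$ such that, for every $\gamma\in\mathcal H\setminus\mathcal E$ with $\|\gamma-1\|_{C^3}<\delta_0$, the following holds for some $r>0$. Whatever $\sigma,V>0$ are, there is no needle crystal whose profile is invariant under rotation by $\pi/2$ and satisfies $\|\zeta\|_*\le r$.
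\end{theorem}

{\bf Remark.} The space $\mathcal H$ may consist of all smooth invariant functions, or it may be a Banach space of real analytic ones. For every $\gamma$ in either theorem, the equations have approximate solutions in the same class with error $O(\eps^N)$ for all $N$ (Lemma~\ref{lm:approx}). So neither theorem can be read off from a power series in $\eps$.

{\bf Remark.} Both results are generic. They do not decide the problem for a prescribed energy such as $\gamma=1$, and they give no formula for $V_j$. For each $\gamma\in\A$, Proposition~\ref{pr:mu} reduces the question to the zeros of one scalar function. Theorem~\ref{th:non} leaves open the existence of dendrites that depart from the paraboloid far behind the tip. Stability is not considered.

\subsection{Notation}
Put $\vr=(a^2+|\xi|^2)^{1/2}$. The class $\Sigma^j$ consists of the smooth functions with $|\partial^\iota c|\le C_\iota\vr^{j-|\iota|}$ for all $\iota$. The vector fields $X_1=\partial_1$, $X_2=\partial_2$, $X_3=a^{-1}\Omega$ have weight one, and $T$ has weight two. We write $\D^r$ for the linear combinations, with coefficients in $\Sigma^0$, of products of these fields of total weight at most $r$. Since $\vr^2\nabla=a^2\nabla+\xi T+\xi^\perp\Omega$, we have
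\be\label{fields}
\vr\,\partial_j\in\D^2,\qquad\vr^{-1}T\in\D^1 .
\ee
We treat two cases together.
\begin{itemize}
\item[(A)] $\gamma\in\A$. Here a \emph{symmetric} function of $\xi$ is a radial one.
\item[(C)] $\gamma$ has cubic symmetry and $\|\gamma-1\|_{C^3}<\delta_0$. Here \emph{symmetric} means invariant under rotation by $\pi/2$.
\end{itemize}
In both cases $D^2\gamma(\mathbf e_3)$ is a multiple $d_0>0$ of the identity on $\mathbf e_3^\perp$. Constants, and the meaning of ``small'', may depend on $\Theta$, on the Sobolev index, on a lower bound for $D^2\gamma$, and on bounds for finitely many derivatives of $\gamma$. They do not depend on $\eps$ unless indicated.

\subsection{Previous work}
For the Stefan problem with surface tension, global weak solutions were constructed by Luckhaus \cite{Lu} and local classical solutions by Escher, Pr\"uss and Simonett \cite{EPS}. Had\v zi\'c \cite{Ha} and Pr\"uss, Simonett and Zacher \cite{PSZ} proved nonlinear stability of steady spheres in bounded containers. Our starting point is \cite{Ha}, where orthogonality conditions remove the kernel of the linearized operator and an energy method controls the rest. For a growing crystal the main degeneracy lies in the cokernel, and it affects existence itself.

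The paraboloids are due to Ivantsov \cite{Iv}. That surface tension selects discrete velocities is the prediction of \emph{microscopic solvability} theory, obtained by numerical and formal asymptotic methods \cite{Me,BP,BHL,Ta}; see the survey \cite{KKL}. The axisymmetric three-dimensional case is treated formally in \cite{BL}. For cubic anisotropy, Ben Amar and Brener \cite{BB} argued that each azimuthal harmonic carries its own solvability condition, and that these conditions force the shape away from the paraboloid. Brener \cite{Br} proposed a tail with fins. Theorems~\ref{th:ex} and~\ref{th:non} prove generic forms of the selection prediction and of this obstruction.

The closest rigorous work we know concerns reduced planar models. It includes the local geometric model of Amick and McLeod \cite{AM} and Xie's results on steady needle crystals in a one-sided model; see the account in \cite{Xi}. We know of no earlier proof of either theorem in three dimensions.

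\subsection{Motivation, methods and plan of the paper}
Near the tip, the linearization of \eqref{GT} has the symbol
\[
i\,\xi\cdot p/|p|-a+\eps d_0|p|^2/a .
\]
At $\xi=0$ it vanishes on the circle $|p|=k$, where
\be\label{k}
\eps d_0k^2=a^2 .
\ee
The Poisson bracket of its real and imaginary parts has a fixed sign there. As in H\"ormander's theory of unsolvable equations \cite{Ho}, this leads to an a-priori estimate with a loss of derivatives for the operator, and to approximate null vectors for its adjoint. These are the adjoint modes of solvability theory \cite{BHL,BL}, and each gives an orthogonality condition. In case (A) there is one condition, which the velocity can satisfy. In case (C) there are at least two, and one parameter is not enough.

As in Beale's work on capillary water waves \cite{Be}, we compensate for the cokernel by additional unknowns. Ours are the amplitudes of rapidly oscillating perturbations of $\gamma$. The amplitude needed in case (A) is $O(k^{-N})$ for all $N$, so a $C^\infty$-small change of $\gamma$ can give it either sign. This makes it unnecessary to compute exponentially small terms.

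Section~\ref{se:sp} introduces the function spaces, and Section~\ref{se:fix} reduces the problem to an equation for $\zeta$. The a-priori estimates are in Section~\ref{se:ap} and the orthogonality conditions in Section~\ref{se:or}. The two theorems are proved in Sections~\ref{se:ex} and~\ref{se:non}.

\section{Function spaces}\label{se:sp}

For $0\le\alpha\le3$ let $L^2_\alpha$ be $L^2(\R^2)$ with the weight $w_\alpha=(1+|\xi|^2/4)^{-\alpha}$. Put
\[
Z=T+2,\qquad B=-\Delta+2Z,\qquad A=B-X_3^2 .
\]
We have $-2\alpha w_\alpha\le Tw_\alpha\le0$ and $Tw_\alpha+\frac12\Delta w_\alpha\le0$. Integration by parts then gives, in $L^2_\alpha$,
\be\label{accr}
\la Bf,f\ra\ge\|\nabla f\|^2+2\|f\|^2,\qquad \|f\|^2\le\la Zf,f\ra\le(1+\alpha)\|f\|^2 .
\ee
The operator $B$ generates the Mehler semigroup
\be\label{mehler}
\widehat{e^{-tB}f}(p)=e^{-|p|^2(e^{4t}-1)/4}\hat f(e^{2t}p),
\ee
which preserves the Schwartz class and commutes with rotations. Thus $B-2$ is m-accretive. On the angular mode $e^{im\phi}$ we have $A=B+m^2/a^2$.

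A function $\Phi(z,m)$, holomorphic in $z$ and bounded on $\{\re z\ge2\}\times\mathbb Z$, defines an operator $\Phi=\Phi(B,m)$ mode by mode. By Sz.-Nagy's theorem \cite[Ch.~I]{SF}, every contraction semigroup on a Hilbert space is the compression of a unitary group. The spectral theorem for that group yields
\be\label{vN}
\|\Phi\|\le\sup|\Phi|,\qquad\qquad \re\Phi\ge|\Psi|^2\ \Longrightarrow\ \la\Phi f,f\ra\ge\|\Psi f\|^2 .
\ee
Let $\lambda=(z+m^2/a^2)^{1/2}$, so that the corresponding operator is $R=A^{1/2}$. For $s\in\R$ define $H^s_\alpha$ by the norm $\|f\|_{s,\alpha}=\|R^sf\|_{L^2_\alpha}$.

An operator has \emph{type} $(r,j)$ if it is bounded from $H^{s+r}_{\alpha+j}$ to $H^s_\alpha$ for all $s$ and all $\alpha\in[0,3-j]$. By \eqref{vN}, a function $\Phi=O(|\lambda|^r)$ has type $(r,0)$. The next two lemmas are proved in the appendix.

\begin{lemma}\label{lm:sp}
\begin{enumerate}
\item[(a)] For even $s\ge0$, $\|f\|_{s,\alpha}$ is equivalent to the sum of the $L^2_\alpha$ norms of the derivatives of weight at most $s$. For real $s$, $H^s_\alpha=\vr^\alpha H^s_0$ and $(H^s_\alpha)^*=H^{-s}_\alpha$. The interpolation inequalities hold along every segment in the $(s,\alpha)$-plane. The embedding $H^s_\alpha\subset H^{s'}_{\alpha'}$ is compact if $s'<s$ and $\alpha'>\alpha$.
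\item[(b)] For $j=0,1$, the elements of $\vr^{-j}\D^r$ have type $(r,j)$.
\item[(c)] We have $|f|\le C\vr^{\alpha-1}\|f\|_{4,\alpha}$. If $s\ge8$ and $\alpha\ge\alpha_1+\alpha_2-1$, then $\|fg\|_{s,\alpha}\le C\|f\|_{s,\alpha_1}\|g\|_{s,\alpha_2}$.
\item[(d)] Let $W$ be a real power of $R$, or $W=(1+\delta A)^{-1}$ with $0<\delta\le1$. Then $WTW^{-1}-T$ has type $(0,0)$, and $WQW^{-1}-Q$ has type $(1,1)$ for $Q\in\vr^{-1}\D^2$. Conjugation by $W$ preserves every type. All bounds are uniform in $\delta$.
\end{enumerate}
\end{lemma}

Let $\omega=a^{-1}\eta\,e^{a^2-\eta^2}$ and $N_mf=-\omega^{-1}(\omega f')'+m^2\eta^{-2}f$. For $\re z>0$, let $f_\pm$ be the variational solution of $(N_m+z)f=0$, $f(a)=1$, on $I_+=(a,\infty)$ or $I_-=(0,a)$. Set
\be\label{M}
M_\pm(z,m)=\mp f_\pm'(a)=\int_{I_\pm}\big(|f_\pm'|^2+(m^2\eta^{-2}+z)|f_\pm|^2\big)\,\omega\,d\eta ,
\ee
and write $M=M_+$ and $S=2/(M_++M_-)$.

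\begin{lemma}\label{lm:M}
The following hold for $\re z\ge2$.
\begin{enumerate}
\item[(a)] $M_\pm=\lambda+O(1)$ and $\re M_\pm\ge c|\lambda|$.
\item[(b)] $2a|M(z,0)|\le\vartheta|z|$ for a constant $\vartheta<1$.
\item[(c)] $a\re M(z,m)\ge aM(2,4)>1$ if $|m|\ge4$.
\end{enumerate}
\end{lemma}

Hence $S-R^{-1}$ has type $(-2,0)$ and $SM-1$ has type $(-1,0)$. Applying \eqref{vN} to $S$ and to $1/M$ gives
\be\label{Spos}
\la Sf,f\ra\ge c\|f\|_{-1/2,\alpha}^2,\qquad\la Mf,f\ra\ge c\|f\|_{1/2,\alpha}^2 .
\ee
We now fix $\beta$ so that
\be\label{beta}
0<\beta\le\tfrac14,\qquad1+\beta<aM(2,4).
\ee
From here on, an omitted weight index is $\beta$, and $w=w_\beta$. In particular $\|\cdot\|_*$ is equivalent to $\|\cdot\|_{18}$. We also put $\X^s=H^{s+1}_\beta\cap H^{s+2}_{\beta+1}$.

\section{Fixing the domain. The boundary equation}\label{se:fix}

Let $\rho^2=\eta^2+|\xi|^2$. The chain rule gives
\be\label{grad}
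\rho\nabla_x=n\,\partial_\eta+e_1\partial_1+e_2\partial_2+e_3\eta^{-1}\Omega,
\ee
where $\rho n=(\xi,\eta)$, $\rho e_1=(\eta,0,-\xi_1)$, $\rho e_2=(0,\eta,-\xi_2)$ and $\rho e_3=(-\xi_2,\xi_1,0)$. It also gives
\[
L:=\rho^2(\Delta_x+2\partial_{x_3})=\Delta_\xi-2T+\eta^{-2}\Omega^2+\partial_\eta^2+(\eta^{-1}+2\eta)\partial_\eta .
\]
On the mode $m$ we have $-Lv=e^{-\eta^2}(N_m+B)(e^{\eta^2}v)$. For $\Gamma=\{\eta=h(\xi)\}$, the first two conditions in \eqref{heat} say that $-Lu=2(h+Th)\,\delta(\eta-h)$.

\begin{lemma}\label{lm:U}
Let $s\ge10$ and $0<\alpha\le1$. If $\zeta$ is small in $H^{s+1}_\alpha$, then \eqref{heat} has a unique bounded solution. Its trace $\U(\zeta)=u|_\Gamma\in H^s_\alpha$ depends analytically on $\zeta$. Moreover $\U(0)=0$ and
\be\label{P0}
D\U(0)=P_0:=S(Z-aM).
\ee
For $\alpha=\beta$ and small $\zeta_0$,
\be\label{Urem}
\|(D\U(\zeta_0)-P_0)\zeta\|_s\le C\|\zeta_0\|_{s+1}\|\zeta\|_{s+1,\beta+3/4}.
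\ee
\end{lemma}

\begin{proof}
A bounded entire solution of $\Delta u+2\partial_3u=0$ has Fourier transform supported at the origin, so it is constant. This proves uniqueness.

\emph{Step 1: existence.} Take $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $a$, and a compact interval $I\subset(0,\infty)$ with $\operatorname{supp}\chi$ in its interior. Substitute $\eta+\chi(\eta)\zeta(\xi)$ for $\eta$, and let $J=1+\chi'\zeta$. This replaces $\partial_\eta$ by $J^{-1}\partial_\eta$, and each $Y\in\{X_i,T\}$ by $Y-\chi(Y\zeta)J^{-1}\partial_\eta$. Multiply the equation by $J$ and keep the second-order terms in divergence form. Then $v=u-u_0$ must satisfy
\be\label{flat}
(-L+Q(\zeta))v=2(T+1)\zeta\,\delta_a-Q(\zeta)u_0 .
\ee
Here $Q(\zeta)v$ is a sum of terms
\[
Y(cY'v),\qquad cYv,\qquad cTv,\qquad 2\chi(T\zeta)\partial_\eta v,\qquad Y,Y'\in\{X_i,\partial_\eta\},
\]
up to sign. Each coefficient $c$ is smooth in $\eta$, supported in $I$, rational in $(\zeta,X\zeta)$, and zero for $\zeta=0$.

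Put $r=s-\frac12$ and
\[
\mathcal W_\alpha=L^2(I;H^{r+1}_\alpha)\cap H^1(I;H^r_\alpha),\qquad
\mathcal W'_\alpha=L^2(I;H^{r-1}_\alpha)+\partial_\eta L^2(I;H^r_\alpha),
\]
where the functions defining $\mathcal W_\alpha'$ are extended by zero. By the trace theorem \cite[Ch.~1, Thm.~3.1]{LM}, $\mathcal W_\alpha\subset C(I;H^s_\alpha)$. By its dual, $g\delta_a\in\mathcal W'_\alpha$ for $g\in H^{s-1}_\alpha$.

The operator $N_m$ is self-adjoint and nonnegative in $L^2(\omega\,d\eta)$, and it commutes with $B$. Its form controls $\partial_\eta v$ and $mv$ on $I$. For $y\ge0$ and $\re z\ge2$ we have $2|y+z|\ge y+|z|$, and $|\lambda|$ is comparable to $|z|^{1/2}+|m|$. The spectral theorem for $N_m$ and \eqref{vN} therefore show that $L^{-1}$, followed by restriction to $I$, maps $\mathcal W'_\alpha$ boundedly into $\mathcal W_\alpha$. By Lemma~\ref{lm:sp}(b,c), both $Q(\zeta):\mathcal W_\alpha\to\mathcal W'_\alpha$ and $Q(\zeta)u_0\in\mathcal W'_\alpha$ are analytic in $\zeta\in H^{s+1}_\alpha$ and vanish at $\zeta=0$. A Neumann series solves \eqref{flat}, and $\U(\zeta)=v(\cdot,a)$.

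The function $e^{\eta^2}v$ lies in the form domain, so $u$ is a weak solution in all of $\R^3$. For the same reason $v$ is bounded for $\eta\ge\min I$ and tends to zero uniformly as $\eta\to\infty$. In the remaining part of the solid, $u$ grows at most polynomially by interior estimates. It is then bounded by the maximum principle, with the supersolutions $(C-x_3)^N$ as barriers.

\emph{Step 2: the derivative.} Let $\dot v=Dv(0)\zeta$ and $g=\dot v(\cdot,a)$. The terms of $Q(\zeta)u_0$ that are linear in $\zeta$ contain no mass at $\eta=a$. So $[\partial_\eta\dot v]=-2(T+1)\zeta$. The function $v_1=\dot v-\chi\zeta u_0'$ solves $Lv_1=0$ on both sides of $\eta=a$, with traces $g$ from below and $g+2a\zeta$ from above. By \eqref{M}, its normal derivatives are $(M_--2a)g$ and $-(M_++2a)(g+2a\zeta)$. Since $u_0''(a+)=4a^2+2$, we obtain
\[
-(M_++M_-)g-2aM\zeta+2\zeta=-2(T+1)\zeta .
\]
This is \eqref{P0}.

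\emph{Step 3: the remainder.} The difference $Dv(\zeta_0)\zeta-\dot v$ solves \eqref{flat}, with $Q(\zeta_0)$ on the left and right-hand side
\[
-Q(\zeta_0)\dot v-(DQ(\zeta_0)-DQ(0))[\zeta]\,u_0-DQ(\zeta_0)[\zeta]\,v(\zeta_0).
\]
Each term is a product of a factor of weight index $\beta$, bounded by $C\|\zeta_0\|_{s+1}$, and a factor of weight index $\beta+\frac34$, bounded by $C\|\zeta\|_{s+1,\beta+3/4}$. As $\beta\le\frac14$, Lemma~\ref{lm:sp}(c) bounds it in $\mathcal W_\beta'$. This gives \eqref{Urem}.
\end{proof}

Let $G(\zeta,\gamma)$ be $H_\gamma$ on $\{\eta=a+\zeta\}$, as a function of $\xi$. It is linear in $\gamma$. Needle crystals are exactly the solutions of
\be\label{F}
F(\zeta,\eps\gamma):=\U(\zeta)+\eps G(\zeta,\gamma)=0 .
\ee
We write $\K=D_\zeta G(0,\gamma)$ and $P_\eps=P_0+\eps\K$.

\begin{lemma}\label{lm:G}
Let $s\ge10$ be even. Near zero, $G(\cdot,\gamma):\X^s\to H^s$ is smooth, and its $j$-th derivative is bounded by $C\|\gamma\|_{C^{s+2+j}}$. Moreover
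\be\label{Grem}
\|(D_\zeta G(\zeta_0,\gamma)-\K)\zeta\|_s\le C\|\zeta_0\|_{\X^s}\big(\|\zeta\|_{s+1,\beta+3/4}+\|\zeta\|_{s+2,\beta+5/4}\big).
\ee
On symmetric functions, $\K$ agrees modulo $\vr^{-1}\D^1$ with
\[
\K_0=-w^{-1}\sum_{i,j}X_i\big(wb^{ij}X_j\,\cdot\,\big).
\]
In case (A), $b^{ij}=\vr^{-1}d\,\delta^{ij}$, where $d\in\Sigma^0$ is radial, bounded below by a positive constant, and $d(0)=d_0$. In case (C), $b^{ij}=\vr^{-1}(\delta^{ij}+h^{ij})$, where $h^{ij}=h^{ji}\in\Sigma^0$ and $|h|+|Th|\le C(\Theta)\delta_0$.
\end{lemma}

\begin{proof}
Compute $G=\operatorname{div}_xD\gamma\big(\rho\nabla_x(\eta-\zeta)\big)$ from \eqref{grad}. The result is
\[
G=\vr^{-1}\Big(g^0-\sum g^{ij}X_iX_j\zeta\Big).
\]
The coefficients are smooth functions of $(\zeta,X\zeta)$ with values in $\Sigma^0$, and they are linear in $D^2\gamma$. Note that $\Sigma^{-1}\subset H^s$ because $\beta>0$. When derivatives of total weight $s$ fall on a coefficient, at most one factor receives weight more than $s/2$. The other factors are bounded by Lemma~\ref{lm:sp}(c). This proves the first assertion, and the product estimate gives \eqref{Grem} as in Step 3 above.

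At $\zeta=0$ we have $g^{ij}=e_i\cdot D^2\gamma(n)e_j$. For $\gamma=1$ this equals $\delta^{ij}-v_iv_j$ with $v=(\xi_2,-\xi_1,a)/\vr$. Since $\sum v_jX_j=0$, the term $v_iv_j$ contributes only an element of $\D^1$. This settles case (C).

In case (A), for radial $f$ and $r=|\xi|$, the second-order part is $d\,f_{rr}+\tilde d\,f_r/r$. Here $d$ is the value of $D^2\gamma$ on the unit tangent to the meridian, and $\tilde d\in\Sigma^0$ is radial with $\tilde d(0)=d(0)$. So this part equals $d\Delta f+cTf$ with $c\in\Sigma^{-2}$, and $cT\in\D^1$.
\end{proof}

\section{A-priori estimates}\label{se:ap}

Call an operator \emph{admissible} if it has the form
\be\label{adm}
P=ST-a+\eps\K_0+E+\eps E',
\ee
where $E$ has type $(-1,0)$ and $E'$ has type $(1,1)$, with bounds independent of $\eps$. The operator $P_\eps$ is admissible on symmetric functions. By Lemma~\ref{lm:sp}(d), conjugation by $W$ preserves admissibility. Put
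\[
\mathcal N_s(\zeta)=\|T\zeta\|_{s-1}+\|\zeta\|_{s-1/2}+\eps^{3/4}\|\zeta\|_{s+1,\beta+3/4}+\eps^{5/4}\|\zeta\|_{s+2,\beta+5/4}.
\]

\begin{lemma}[Energy estimate]\label{lm:en}
Let $\delta_0$ be small, depending only on $\Theta$. Let $s\in\R$, let $P$ be admissible and let $\eps\ge0$ be small. For symmetric $\zeta\in H^{s+2}$,
\be\label{en}
\mathcal N_s(\zeta)\le C(\|P\zeta\|_s+\|\zeta\|_{s-1}).
\ee
In case (A), the right-hand side also bounds $\eps^{3/2}\|\zeta\|_{\X^s}$.
\end{lemma}

\begin{proof}
Set $\mathcal R=\|P\zeta\|_s+\|\zeta\|_{s-1}+\eps\|\zeta\|_{s+1,\beta+3/4}$.

\emph{Step 1: the multiplier.} Let $f=R^{s-1/2}\zeta$. Then $\tilde Pf=R^{s-1/2}P\zeta$ for an admissible $\tilde P$. We test this equation with
\[
Yf=Tf+\Big(\frac34+\frac{Tw}{2w}\Big)f .
\]
Integration by parts gives $-a\la f,Yf\ra=\frac a4\|f\|_0^2$. By \eqref{Spos},
\[
\la STf,Yf\ra\ge c\|Tf\|_{-1/2}^2-C\|f\|_{-1/2}^2 .
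\]
Next, $[X_i,T]=\iota_iX_i$ with $(\iota_1,\iota_2,\iota_3)=(1,1,0)$. Therefore
\be\label{bracket}
\la\K_0f,Yf\ra=\int w\sum_{i,j}\Big(\iota_ib^{ij}-\frac12Tb^{ij}-\frac14b^{ij}\Big)X_if\,X_jf+\la Q_1f,f\ra
\ee
with $Q_1\in\vr^{-1}\D^1$.

In case (C), we use $|\nabla f|^2\ge a^2\vr^{-2}|Xf|^2$. The sum in \eqref{bracket} is at least
\[
\vr^{-1}\Big(|\nabla f|^2+\frac{|\xi|^2}{2\vr^2}|Xf|^2-\Big(\frac14+C\delta_0\Big)|Xf|^2\Big)\ge\vr^{-1}\Big(\frac14-C\delta_0\Big)|Xf|^2\ge0 .
\]
In case (A), the sum equals $\vr^{-1}(\frac34d_0+c|\xi|^2)|\nabla f|^2$ with $c\in\Sigma^{-2}$, and $|\xi|^2|\nabla f|^2=(Tf)^2$. So the integral is at least $\la Q_2f,Tf\ra$, where $Q_2=\vr^{-1}cT\in\vr^{-1}\D^1$.

The terms involving $\tilde Pf$, $E$, $\eps E'$, $\eps Q_1$ and $\eps Q_2$ are all bounded by
\[
C\big(\|\tilde Pf\|_{1/2}+\|f\|_{-1/2}+\eps\|f\|_{3/2,\beta+1}\big)\big(\|Tf\|_{-1/2}+\|f\|_{-1/2}\big).
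\]
Returning to $\zeta$ by Lemma~\ref{lm:sp}(d), we conclude that
\be\label{en1}
\|T\zeta\|_{s-1}+\|\zeta\|_{s-1/2}\le C\mathcal R .
\ee

\emph{Step 2: ellipticity.} Let $\alpha\in\{\beta,\beta+\frac14\}$. Use $A=-\sum X_i^2+2Z$ and Lemma~\ref{lm:G}. In case (C), absorb the terms $h^{ij}X_iX_j$. This gives
\[
\|f\|_{2,\alpha+1}\le C\big(\|\K_0f\|_{0,\alpha}+\|Tf\|_{0,\alpha+1}+\|f\|_{1,\alpha+1}\big).
\]
By interpolation and \eqref{fields},
\[
\|Tf\|_{0,\alpha+1}^2\le C\|Tf\|_{-1,\alpha}\|Tf\|_{1,\alpha+2}\le C\|Tf\|_{-1,\alpha}\|f\|_{2,\alpha+1}.
\]
Take $f=R^s\zeta$ and solve the conjugated equation \eqref{adm} for $\eps\K_0f$. After absorbing $\|f\|_{1,\alpha+1}$ by interpolation, we find
\be\label{en2}
\eps\|\zeta\|_{s+2,\alpha+1}\le C(\mathcal R+\|\zeta\|_{s,\alpha}).
\ee
Now take $\alpha=\beta+\frac14$ and $n=\|\zeta\|_{s+2,\beta+5/4}$. Interpolation with \eqref{en1} gives
\[
\|\zeta\|_{s,\beta+1/4}\le C\mathcal R^{4/5}n^{1/5},\qquad\|\zeta\|_{s+1,\beta+3/4}\le C\mathcal R^{2/5}n^{3/5}.
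\]
The first bound and \eqref{en2} give $\eps^{5/4}n\le C\mathcal R$. The second then gives $\mathcal N_s(\zeta)\le C\mathcal R$. The last term of $\mathcal R$ is at most $\eps^{1/4}\mathcal N_s(\zeta)$ and can be absorbed. This proves \eqref{en}.

\emph{Step 3: radial functions.} For radial $f$ we have $\vr|\nabla f|\le a|\nabla f|+|Tf|$. Hence
\[
\|\Delta f\|_0^2=-\int\nabla(w\Delta f)\cdot\nabla f\le C\|f\|_{3,\beta+1}(\|Tf\|_0+\|f\|_1).
\]
Apply this to $f=R^{s-1}\zeta$, and use \eqref{en1} and \eqref{en2} with $\alpha=\beta$. We obtain $\eps\|\zeta\|_{\X^s}\le C(\mathcal R+\|\zeta\|_s)$. Since $\|\zeta\|_s\le C\mathcal R^{2/3}\|\zeta\|_{\X^s}^{1/3}$, the last assertion follows.
\end{proof}

\begin{lemma}[Regularity]\label{lm:reg}
Let $P$ be admissible, $\zeta$ symmetric and $P\zeta\in H^s$. Suppose that either $\eps=0$ and $\zeta\in H^{s-1}$, or $\eps>0$ is small and $\zeta\in H^s$. Then the estimates of Lemma~\ref{lm:en} hold for $\zeta$, with finite left-hand sides.
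\end{lemma}

\begin{proof}
For $\eps=0$, \eqref{en} extends to $H^{s+1}$ by density. In either case we may therefore apply Lemma~\ref{lm:en} to $W\zeta$ and $WPW^{-1}$, where $W=(1+\delta A)^{-1}$. Let $\delta\to0$.
\end{proof}

\begin{lemma}[Zero surface tension]\label{lm:zero}
For $s\ge4$ and symmetric $\zeta\in H^{s+1}$ with $\zeta(0)=0$,
\be\label{zero}
\|\zeta\|_{s-1/2}\le C\|P_0\zeta\|_s .
\ee
Every symmetric $g\in H^\infty=\bigcap_sH^s$ equals $P_0\zeta$ for a symmetric $\zeta\in H^\infty$ with $\zeta(0)=0$.
\end{lemma}

\begin{proof}
Write $\mathcal T=Z-aM=S^{-1}P_0$. It preserves angular modes.

\emph{Step 1: the modes $|m|\ge4$.} These vanish at the origin. By Lemma~\ref{lm:M}(c), \eqref{vN} applied to $1/M$, and \eqref{accr},
\[
-\la\mathcal T\zeta,\zeta\ra\ge(aM(2,4)-1-\beta)\|\zeta\|_0^2 .
\]
The constant is positive by \eqref{beta}. With \eqref{en} and interpolation this gives \eqref{zero}. The same inequality holds for $\mathcal T^*$, so the Hahn--Banach theorem provides a solution of $P_0\zeta=g$ in $H^0$. By Lemma~\ref{lm:reg} it lies in $H^\infty$. It remains to treat radial functions.

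\emph{Step 2: a contraction.} Put $\Psi=MB^{-1}$. Then $\|2a\Psi\|\le\vartheta$ by Lemma~\ref{lm:M}(b), and
\be\label{split}
\mathcal T=(1-2a\Psi)Z+a\Psi\Delta .
\ee
For $c\ge0$ we have $\|(Z+c)\zeta\|_0\ge\|Z\zeta\|_0\ge\|\zeta\|_0$. With \eqref{fields}, it follows that for $0\le\tau\le1$,
\be\label{low}
(1-\vartheta)\|\zeta\|_0\le\|(Z+c-\tau aM)\zeta\|_0+C\|\zeta\|_{3,\beta+1}.
\ee

\emph{Step 3: band-limited functions.} Let $L_K$ consist of the radial $f\in L^2_0$ with $\hat f$ supported in $\{|p|\le K\}$. Give it the equivalent norm $(\int e^{N|p|^2}|\hat f|^2dp)^{1/2}$. By \eqref{mehler}, $e^{-tB}$ preserves $L_K$ and has norm at most $e^{-2t}$ there. So $\|2a\Psi\|\le\vartheta$ in this norm too. Also $Z$ acts on $\hat f$ as $-p\cdot\nabla_p$, it is invertible on $L_K$, and
\[
\la Zf,f\ra=\int(1+N|p|^2)e^{N|p|^2}|\hat f|^2dp .
\]
Hence $\|\Delta f\|\le KN^{-1/2}\|Zf\|$. For large $N$, \eqref{split} shows that $\mathcal T:L_K\cap H^2_0\to L_K$ is bijective.

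\emph{Step 4: the kernel.} Vertical translates of the paraboloid have the form $\eta=a(1+2t\vr^{-2})^{1/2}$, and $\U$ vanishes on them. Differentiating in $t$ gives $\mathcal T\vr^{-2}=0$.

Conversely, let $\zeta\in H^\infty$ be radial with $\mathcal T\zeta=0$. Then $\Delta\zeta\in L^2_0$ by \eqref{fields}. The operators $1-2a\Psi$ and $Z$ are invertible on the radial parts of both $L^2_0$ and $L^2_\beta$. So \eqref{split} gives $\zeta\in H^2_0$, and $\hat\zeta$ is continuous away from the origin.

Suppose that $\hat\zeta=0$ on $|p|=K$. Cut $\hat\zeta$ there to write $\zeta=\zeta_1+\zeta_2$, with $\zeta_1\in L_K$ and both parts in $H^2_0$. Since $\mathcal T\zeta_1\in L_K$ is orthogonal to $\zeta_2$ in $L^2_0$, \eqref{accr} and \eqref{Spos} give
\[
0=\la\mathcal T\zeta_2,\zeta_2\ra\le\|\zeta_2\|_{0,0}^2-c\|\zeta_2\|_{1/2,0}^2\le(1-c'K)\|\zeta_2\|_{0,0}^2 .
\]
Here we used that $H^{1/2}_0$ embeds in the usual Sobolev space of order $\frac12$. If $K$ is fixed large, then $\zeta_2=0$, and $\zeta_1=0$ by Step 3. The kernel is therefore spanned by $\vr^{-2}$.

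\emph{Step 5: conclusion.} If \eqref{zero} fails, take $\zeta_j$ with $\zeta_j(0)=0$, $\|\zeta_j\|_{s-1/2}=1$ and $\|P_0\zeta_j\|_s\to0$. Any weak limit lies in the kernel, is in $H^\infty$ by Lemma~\ref{lm:reg}, and vanishes at the origin. So it is zero. By compactness $\zeta_j\to0$ in $H^3_{\beta+1}$, then in $H^0$ by \eqref{low}, and then in $H^{s-1}$ by interpolation. This contradicts \eqref{en}.

Finally, approximate $S^{-1}g$ in $H^\infty$ by band-limited radial Schwartz functions. Solve by Step 3, apply Lemma~\ref{lm:reg}, and subtract multiples of $\vr^{-2}$ so that the solutions vanish at the origin. They converge in $H^\infty$ by \eqref{zero}.
\end{proof}

From now on $s\ge10$ is even and all profiles are symmetric and vanish at the origin.

\begin{prop}\label{pr:ap}
For small $\eps>0$ and $\zeta\in\X^s$,
\[
\mathcal N_s(\zeta)\le C\|P_\eps\zeta\|_s .
\]
In case (A), also $\eps^{3/2}\|\zeta\|_{\X^s}\le C\|P_\eps\zeta\|_s$.
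\end{prop}

\begin{proof}
By \eqref{zero},
\[
\|\zeta\|_{s-3/2}\le C\|P_\eps\zeta\|_{s-1}+C\eps\|\zeta\|_{s+1,\beta+1}\le C\|P_\eps\zeta\|_s+C\eps^{1/4}\mathcal N_s(\zeta).
\]
Interpolate the term $\|\zeta\|_{s-1}$ in Lemmas~\ref{lm:en} and~\ref{lm:reg} between this norm and $\|\zeta\|_{s-1/2}$, and absorb.
\end{proof}

\begin{lemma}\label{lm:approx}
\begin{enumerate}
\item[(a)] There are profiles $\zeta^{(j)}\in H^\infty$ such that $\zeta^N=\sum_{j=1}^N\eps^j\zeta^{(j)}$ satisfies $\|F(\zeta^N,\eps\gamma)\|_s\le C_{N,s}\eps^{N+1}$ for all $N$, $s$ and small $\eps$.
\item[(b)] If $r$ is small, every needle crystal with $\|\zeta\|_*\le r$ satisfies $\eps\le Cr$ and $\|\zeta\|_{12}\le C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the Taylor expansion of \eqref{F}, the coefficient of $\eps^j$ is $P_0\zeta^{(j)}$ plus an element of $H^\infty$ determined by the earlier terms. Apply Lemma~\ref{lm:zero}.

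(b) At $\xi=0$ we have $|\U(\zeta)|\le Cr$ and $G(\zeta,\gamma)\ge c>0$. Hence $\eps\le Cr$. By \eqref{zero}, \eqref{F} and interpolation,
\[
\|\zeta\|_{12}\le C\|P_0\zeta\|_{14}\le C\|\zeta\|_{15}^2+C\eps\le C\|\zeta\|_{18}\|\zeta\|_{12}+C\eps .\qedhere
\]
\end{proof}

\section{Orthogonality conditions}\label{se:or}

Let $k$ be given by \eqref{k}. The index $l$ takes the value $0$ in case (A), and the values $0$ and $4$ in case (C). With the Bessel functions $J_l$, put
\[
h_l(\xi)=J_l(|\xi|)\cos l\phi,\qquad\psi_l(\xi)=h_l(k\xi)\,e^{-k|\xi|^2/(4a)} .
\]
Then $\Delta h_l=-h_l$, and all derivatives of $h_l$ are $O((1+|\xi|)^{-1/2})$.

A \emph{packet} is a finite sum of functions $(\partial^\iota h_l)(k\xi)\,\varphi_k(k^{1/2}\xi)$, where $\varphi_k$ stays bounded in the Schwartz space as $k\to\infty$. The operator $\partial_j$ maps a packet to $k$ times a packet. The operators $T$ and $\Omega$ produce at most a factor $k^{1/2}$, and multiplication by $\xi_j$ produces a factor $k^{-1/2}$. Every packet $\psi$ satisfies
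\be\label{packet}
\|\psi\|_r\le Ck^{r-3/4}\qquad(r\in\R).
\ee
For $r=0$ this is a direct integration, and even $r>0$ follow from the rules above. For negative integers, use $h_l=-\Delta h_l$ to write $\psi=k^{-1}\operatorname{div}\psi'+k^{-1/2}\psi''$ with packets $\psi',\psi''$, and iterate. Interpolation gives all other $r$.

\begin{lemma}\label{lm:orth}
For $\zeta\in\X^s$ we have $|\la P_\eps\zeta,\psi_l\ra|\le Ck^{-s-5/4}\mathcal N_s(\zeta)$.
\end{lemma}

\begin{proof}
Adjoints are taken in $L^2_\beta$. Write
\[
P_\eps=(k^{-1}T-a+\eps\K)+(R^{-1}-k^{-1})T+(S-R^{-1})T+E
\]
with $E$ of type $(-1,0)$. By \eqref{packet}, the last two terms contribute at most
\[
C\|T\zeta\|_{s-1}\|\psi_l\|_{-s-1}+C\|\zeta\|_{s-1/2}\|\psi_l\|_{-s-1/2}\le Ck^{-s-5/4}\mathcal N_s(\zeta).
\]
For the second term, note that $|z^{-1/2}-k^{-1}|\le k^{-2}|z|^{-1/2}|z-k^2|$ for $\re z>0$. Also $(A^*-k^2)\psi_l$ is $k^{3/2}$ times a packet. Hence
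\[
\|((R^*)^{-1}-k^{-1})\psi_l\|_{1-s}\le Ck^{-2}\|(A^*-k^2)\psi_l\|_{-s}\le Ck^{-s-5/4},
\]
which we pair with $T\zeta\in H^{s-1}$.

For the first term, $\K$ commutes with $\xi\mapsto-\xi$. So its second-order part is $-a^{-1}d_0\Delta$, up to coefficients of size $O(|\xi|^2)$ at the origin. Put $y=k^{1/2}\xi$ and $\varphi(y)=e^{-|y|^2/(4a)}$. Modulo $k^{-1}$ times a packet, \eqref{k} gives
\begin{align*}
(k^{-1}T-a+\eps\K)^*\psi_l&\equiv-k^{-1}T\psi_l-ak^{-2}(\Delta+k^2)\psi_l\\
&\equiv-k^{-1/2}(\nabla h_l)(k\xi)\cdot(y\varphi+2a\nabla\varphi)=0 .
\end{align*}
The remainder has norm at most $Ck^{-s-5/4}$ in $H^{1/2-s}$, and we pair it with $\zeta\in H^{s-1/2}$.
\end{proof}

We now construct perturbations of $\gamma$ that violate these conditions. The paraboloid is the graph of $a^2/2-(x_1^2+x_2^2)/(2a^2)$. So for every $1$-homogeneous function $g$,
\be\label{G0}
G(0,g)=\Delta_\xi\big[g(\xi/a,1)\big].
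\ee
Fix a nonzero radial function $b\ge0$ in $C_c^\infty(\{1<|y|<2\})$. Define $\gamma_{k,l}$ near $\mathbf e_3$ by
\[
\gamma_{k,l}(\xi/a,1)=k^{-2}h_l(k\xi)\,b(k^{1/2}\xi).
\]
In case (A) extend it by zero. In case (C) copy it to the other five coordinate directions by cubic symmetry, and extend by zero. Adding a multiple of $\gamma_{k,l}$ to $\gamma$ does not change $d_0$.

Put $q_l=G(0,\gamma_{k,l})$. We claim that
\be\label{q}
\|\gamma_{k,l}\|_{C^j}\le C_jk^{j-9/4},\qquad\|q_l\|_s\le Ck^{s-1/2},\qquad
k^{3/2}\la q_l,\psi_{l'}\ra\to-c_l\delta_{ll'}
\ee
as $k\to\infty$, with $c_l>0$.

The first bound holds because the derivatives of $h_l$ are $O(k^{-1/4})$ on the relevant annulus. By \eqref{G0}, the part of $q_l$ coming from $\mathbf e_3$ is $-h_l(k\xi)b(k^{1/2}\xi)$ plus $k^{-1/2}$ times a packet. For this part, the second bound follows from \eqref{packet}. The limit follows from $J_l(t)=(2/\pi t)^{1/2}\cos(t-l\pi/2-\pi/4)+O(t^{-3/2})$.

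In case (C) the four horizontal directions also contribute. Their part is supported in sectors of opening $O(k^{-1/2})$ within $\{|\xi|\ge ck^{1/2}\}$, where $\psi_{l'}$ is exponentially small. Its derivatives of weight at most $s$ are bounded by $C\vr^{-1}k^{s-1/4}$. Since $\beta>0$, its $H^s$ norm is $O(k^{s-1/2})$. This proves \eqref{q}.

For $\mu=(\mu_l)$ define $\mathcal P(\zeta,\mu)=P_\eps\zeta+\eps\sum_l\mu_lq_l$.

\begin{prop}\label{pr:key}
For small $\eps>0$ and $\zeta\in\X^s$,
\be\label{key}
\mathcal N_s(\zeta)+\eps k^{s-1/2}|\mu|\le Ck^{1/4}\|\mathcal P(\zeta,\mu)\|_s .
\ee
In case (A), the right-hand side also bounds $\eps^{3/2}\|\zeta\|_{\X^s}$. Furthermore, if $\|\zeta_0\|_{\X^s}\le\eps^{15/16}$, then
\be\label{rem}
\|(D_\zeta F(\zeta_0,\eps\gamma)-P_\eps)\zeta\|_s\le Ck^{-3/8}\mathcal N_s(\zeta),\qquad
\|G(\zeta_0,\gamma_{k,l})-q_l\|_s\le Ck^{s-9/8}.
\ee
\end{prop}

\begin{proof}
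Let $f=\mathcal P(\zeta,\mu)$ and $m=\eps k^{s-1/2}|\mu|$. By Proposition~\ref{pr:ap} and \eqref{q},
\[
\mathcal N_s(\zeta)\le C\|P_\eps\zeta\|_s\le C(\|f\|_s+m).
\]
Pairing $f$ with each $\psi_l$ gives
\[
c\,\eps k^{-3/2}|\mu|\le k^{-s-3/4}\|f\|_s+k^{-s-5/4}\mathcal N_s(\zeta).
\]
Thus $m\le Ck^{1/4}\|f\|_s+Ck^{-1/4}(\|f\|_s+m)$. This proves \eqref{key} and bounds $\|P_\eps\zeta\|_s$, which gives the assertion in case (A).

The first bound in \eqref{rem} follows from \eqref{Urem} and \eqref{Grem}, because $\eps^{15/16-3/4}\le Ck^{-3/8}$. The second follows from Lemma~\ref{lm:G} and $\|\gamma_{k,l}\|_{C^{s+3}}\le Ck^{s+3/4}$.
\end{proof}

\section{Existence and selection}\label{se:ex}

In this section we are in case (A). All spaces consist of radial functions, and $\gamma_k=\gamma_{k,0}$.

\begin{lemma}\label{lm:index}
For small $\eps>0$, $\mathcal P$ is an isomorphism from $\{\zeta\in\X^s:\zeta(0)=0\}\times\R$ onto $H^s$.
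\end{lemma}

\begin{proof}
By \eqref{key}, $\mathcal P$ is injective. It suffices to show that $P_\eps:\X^s\to H^s$, without the constraint $\zeta(0)=0$, has index zero.

Let $P_*=S(Z+c_*)+\eps\K_0$. As in \eqref{bracket},
\[
\la\K_0f,(Z+c_*)f\ra\ge(c_*-C)\int w\vr^{-1}d\,|\nabla f|^2 .
\]
Fix $c_*$ large and independent of $\eps$, so that this is nonnegative. Then \eqref{Spos} gives
\be\label{coer}
\la P_*f,(Z+c_*)f\ra\ge c\|(Z+c_*)f\|_{-1/2}^2 .
\ee
By Lemma~\ref{lm:sp}(d) we may also assume $\|f\|_{-1/2}\le\|(Z+c_*)f\|_{-1/2}$. In particular $P_*$ is injective on $\X^s$.

Given $\psi\in H^\infty$, the function
\[
f=\int_0^\infty e^{-(c_*+2)t}\psi(e^{-t}\,\cdot)\,dt
\]
lies in $H^\infty$ and solves $(Z+c_*)f=\psi$. So \eqref{coer} implies $\|\psi\|_{-1/2}\le C\|P_*^*\psi\|_{1/2}$. By the Hahn--Banach theorem, for each $g\in H^s$ there is $\zeta\in H^{-1/2}$ with $P_*\zeta=g$. The operator $P_*-a$ is admissible, and each application of Lemma~\ref{lm:reg} to it gains one derivative. After finitely many steps $\zeta\in\X^s$. Hence $P_*$ is an isomorphism.

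Put $P^\tau=(1-\tau)P_\eps+\tau P_*$ for $0\le\tau\le1$. Then $P^\tau-\tau a$ is admissible. Lemma~\ref{lm:reg} and interpolation give $\|\zeta\|_{\X^s}\le C_\eps(\|P^\tau\zeta\|_s+\|\zeta\|_0)$. The operator $S^{-1}P^\tau$ differs from $Z+\tau c_*-(1-\tau)aM$ by an operator of type $(3,1)$. So \eqref{low} yields
\[
\|\zeta\|_{\X^s}\le C_\eps\big(\|P^\tau\zeta\|_s+\|\zeta\|_{3,\beta+1}\big).
\]
The last norm is compact on $\X^s$, so every $P^\tau$ is semi-Fredholm. The index is constant along a norm-continuous path of such operators \cite[Thm.~IV.5.17]{Ka}. It is zero at $\tau=1$, hence at $\tau=0$.
\end{proof}

We use $k$ as the parameter, with $\eps$ determined by \eqref{k}. Let $\A_n$ be the open set of $\gamma\in\A$ with $\|\gamma\|_{C^{n_0}}<n$ and $D^2\gamma>1/n$ on the tangent planes. Here $n_0$ is fixed so large that the constants for $s\le18$ and $N=3$ are uniform on $\A_n$.

\begin{prop}[The solvability function]\label{pr:mu}
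For each $n$ there is $k_n$ such that, for $\gamma\in\A_n$ and $k\ge k_n$, the equation
\be\label{mod}
F\big(\zeta,\eps(\gamma+\mu\gamma_k)\big)=0
\ee
has exactly one solution $(\zeta,\mu)(k,\gamma)$ with $\|\zeta\|_{\X^{10}}\le\eps^{15/16}$ and $|\mu|\le k^{-13}$. It is $C^1$ in $(k,\gamma)$ and satisfies $\|\zeta\|_*\le C\eps$. For each $\gamma$ and $N$,
\be\label{flatmu}
\mu(k,\gamma)=O(k^{-N})\qquad\text{as }k\to\infty .
\ee
If $\gamma+t\gamma_k\in\A_n$ and $|\mu(k,\gamma)-t|\le k^{-13}$, then
\be\label{shift}
\mu(k,\gamma+t\gamma_k)=\mu(k,\gamma)-t .
\ee
\end{prop}

\begin{proof}
Denote the left-hand side of \eqref{mod} by $\tilde F(\zeta,\mu)$. For $s\in\{10,18\}$ consider the convex set
\[
\mathcal O_s=\{\|\zeta\|_{\X^s}\le\eps^{15/16},\ |\mu|\le k^{-s-3}\}.
\]
At each of its points, Proposition~\ref{pr:key}, Lemma~\ref{lm:G} and \eqref{q} give
\begin{align*}
\|(D\tilde F-\mathcal P)(\dot\zeta,\dot\mu)\|_s&\le C\big(k^{-3/8}\mathcal N_s(\dot\zeta)+\eps k^{s-9/8}|\dot\mu|+\eps k^{-2}\|\dot\zeta\|_{\X^s}\big)\\
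&\le Ck^{-1/8}\|\mathcal P(\dot\zeta,\dot\mu)\|_s .
\end{align*}
For large $k$ it follows that
\be\label{inj}
\|\mathcal P(z-z')\|_s\le2\|\tilde F(z)-\tilde F(z')\|_s\qquad(z,z'\in\mathcal O_s).
\ee
This proves uniqueness.

Let $z_N=(\zeta^N,0)$, with $\zeta^N$ from Lemma~\ref{lm:approx}. Consider the map
\[
f\mapsto f-\tilde F(z_3+\mathcal P^{-1}f)
\]
on the ball $\|f\|_s\le2\|\tilde F(z_3)\|_s=O(\eps^4)$. On this ball, \eqref{key} shows that $z_3+\mathcal P^{-1}f$ has $\|\zeta\|_{\X^s}\le C\eps$ and $|\mu|\le Ck^{-s-5}$. So it lies in the interior of $\mathcal O_s$. The map is thus a contraction of the ball into itself, and its fixed point gives a solution. The solution for $s=18$ lies in $\mathcal O_{10}$, so it agrees with the one for $s=10$. Hence $\|\zeta\|_*\le C\eps$.

The implicit function theorem gives $C^1$ dependence on $k$ and on $\gamma$ in the $C^{n_0}$ norm. Taking $z'=z_N$ in \eqref{inj} proves \eqref{flatmu}. Finally, $\gamma$ and $\gamma+t\gamma_k$ have the same $d_0$, so \eqref{shift} follows from uniqueness.
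\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ex}]
Fix $n$ and an integer $j>k_n$.

\emph{Step 1: sign changes.} The two sets
\[
O_j^\pm=\{\gamma\in\A_n:\ \pm\mu(k,\gamma)>0\text{ for some }k>j\}
\]
are open. To see that they are dense, take $\gamma\in\A_n$ and $t_k=\mu(k,\gamma)\mp e^{-k}$. By \eqref{flatmu} and \eqref{q}, $\gamma+t_k\gamma_k\to\gamma$ in $C^\infty$ as $k\to\infty$. By \eqref{shift}, $\mu(k,\gamma+t_k\gamma_k)=\pm e^{-k}$ for large $k$.

\emph{Step 2: simple zeros.} Let $O_j$ be the set of $\gamma\in\A_n$ for which all zeros of $\mu(\cdot,\gamma)$ in $[k_n,j]$ are simple. It is open. By \eqref{shift}, the derivative of $\mu(k,\cdot)$ in the direction $\gamma_k$ is $-1$. Given $\gamma$, compactness of $[k_n,j]$ provides $\kappa_1,\dots,\kappa_m$ such that
\[
(k,t)\mapsto\mu\Big(k,\gamma+\sum_it_i\gamma_{\kappa_i}\Big)
\]
has nonzero $t$-gradient for all $k$ near $[k_n,j]$ and all small $t\in\R^m$. Its zero set is a $C^1$ manifold of dimension $m$. By Sard's theorem, almost every small $t$ is a regular value of the projection $(k,t)\mapsto t$ on this manifold. For such $t$ the perturbed energy lies in $O_j$. So $O_j$ is dense.

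\emph{Step 3: conclusion.} Remove from $\A$ the meagre union, over all $n$ and $j$, of the sets $\A_n\setminus(O_j^+\cap O_j^-\cap O_j)$. Let $\gamma\in\A_n$ be one of the remaining energies. Then $\mu(\cdot,\gamma)$ changes sign beyond every $j$ and has only simple zeros. Its zeros therefore form an increasing sequence tending to infinity. Each zero gives a needle crystal with
\[
V=\frac{2a^2}{\sigma d_0k^2},\qquad\|\zeta\|_*\le CV .
\]
Conversely, if $r$ is small, Lemma~\ref{lm:approx}(b) shows that every needle crystal with $\|\zeta\|_*\le r$ has $k\ge k_n$ and $(\zeta,0)\in\mathcal O_{10}$. So it is one of these. Having at least $j$ sign changes is an open condition on $\gamma$, which proves the last statement of the theorem.

It remains to check the shape. If $\Gamma\in C^{i,\alpha}$, the Schauder estimates for \eqref{heat} give $u|_\Gamma\in C^{i,\alpha}$. The elliptic equation \eqref{GT} then gives $\Gamma\in C^{i+2,\alpha}$. Thus $\Gamma$ is smooth. The angle between $\nu$ and $\mathbf e_3$ is
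\[
\theta=\arctan\frac{|\xi|}{a+\zeta}-\arctan\zeta',
\]
where the prime is the radial derivative. By Lemma~\ref{lm:sp}(c), $\vr^i\partial^i\zeta=O(\eps\vr^{\beta-1})$ for $i\le2$. Hence $\theta'=a\vr^{-2}(1+O(\eps))$, and $\theta$ increases from $0$ to $\pi/2$. Both principal curvatures are positive.
\end{proof}

\section{Nonexistence}\label{se:non}

\begin{proof}[Proof of Theorem~\ref{th:non}]
We are in case (C), and we take $s=10$. Let $\mathcal C_n$ be the open set of $\gamma\in\mathcal H$ with $\|\gamma-1\|_{C^3}<\delta_0$ and $\|\gamma\|_{C^{n_0}}<n$. Choose $\eps_n$ so that, for $\gamma\in\mathcal C_n$ and $\eps<\eps_n$, the estimates of Sections~\ref{se:ap} and~\ref{se:or} hold and $k$ is large enough for the absorption below.

By Lemma~\ref{lm:approx}(b) we can choose $r_n>0$ so that every needle crystal with $\gamma\in\mathcal C_n$ and $\|\zeta\|_*\le r_n$ has $\eps<\eps_n$ and $\|\zeta\|_{12}\le C\eps$. Let $\mathcal Z_n$ be the set of pairs $(\gamma,\eps)$ for which such a crystal exists.

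Fix $(\gamma_*,\eps_*)\in\mathcal C_n\times(0,\eps_n)$. Invariant polynomials are dense among smooth invariant functions. So we can choose linearly independent $g_0,g_4\in\mathcal H$ and a closed neighbourhood $\mathcal V=\mathcal V_1\times[\eps_-,\eps_+]$ of this point, with $\eps_+\le2\eps_-$, such that
\[
\|g_l-\gamma_{k,l}\|_{C^{s+2}}\le1\qquad\text{for all }(\gamma,\eps)\in\mathcal V,\quad k=k(\gamma,\eps).
\]

\emph{Step 1: a Lipschitz bound.} Suppose that $(\gamma,\eps)$ and $(\gamma',\eps')$ belong to $\mathcal Z_n\cap\mathcal V$, with profiles $\zeta$ and $\zeta'$, and that $\gamma'=\gamma+\mu_0g_0+\mu_4g_4$. Subtracting the two equations gives
\[
F(\zeta',\eps\gamma)-F(\zeta,\eps\gamma)+\eps\sum_l\mu_lG(\zeta',g_l)=(\eps-\eps')\,G(\zeta',\gamma').
\]
Apply \eqref{rem} along the segment from $\zeta$ to $\zeta'$. We obtain
\[
\|\mathcal P(\zeta'-\zeta,\mu)\|_s\le Ck^{-3/8}\mathcal N_s(\zeta'-\zeta)+C\eps k^{s-9/8}|\mu|+C|\eps-\eps'| .
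\]
By \eqref{key}, the first two terms on the right are at most $Ck^{-1/8}$ times the left-hand side. Absorbing them and using \eqref{key} again, we find
\be\label{lip}
|\mu_0|+|\mu_4|\le C_{\mathcal V}\,|\eps-\eps'| .
\ee

\emph{Step 2: the exceptional set.} Let $\mathcal E_{\mathcal V}$ be the projection of $\mathcal Z_n\cap\mathcal V$ to $\mathcal H$. By \eqref{lip}, it meets every translate of the plane spanned by $g_0,g_4$ in a Lipschitz image of a subset of $\R$. Such a set has two-dimensional Lebesgue measure zero.

The set $\mathcal E_{\mathcal V}$ is also closed. Indeed, along a convergent sequence of energies, a subsequence of the values $\eps$ converges, and the profiles converge weakly in $H^{18}_\beta$ and strongly in $H^{12}_1$. The term $\U$ passes to the limit by Lemma~\ref{lm:U} with $\alpha=1$, and $G$ converges locally uniformly. The limit profile solves \eqref{F} and satisfies $\|\zeta\|_*\le r_n$.

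Thus $\mathcal E_{\mathcal V}$ is nowhere dense. It is shy, as one sees from normalized Lebesgue measure on a disc in that plane. Since $\mathcal H$ is separable, countably many of the neighbourhoods $\mathcal V$ cover $\mathcal C_n\times(0,\eps_n)$. Let $\mathcal E$ be the union of the corresponding sets $\mathcal E_{\mathcal V}$, over all $n$. It is meagre and shy. For $\gamma\in\mathcal C_n\setminus\mathcal E$ the theorem holds with $r=r_n$.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lm:sp} and~\ref{lm:M}}

\begin{proof}[Proof of Lemma~\ref{lm:sp}]
(a) By \eqref{accr}, $\|Xf\|^2\le\la Af,f\ra$. Integration by parts shows that
\[
\|Af\|^2=\sum\|X_iX_jf\|^2+4\|Tf\|^2
\]
up to an error $O\big((\|X^2f\|+\|Tf\|+\|Xf\|+\|f\|)(\|Xf\|+\|f\|)\big)$. This proves the norm equivalence for $s=2$. A check on the generators gives
\[
[A,\vr^{-j}\D^r]\subset\vr^{-j}\D^{r+1},\qquad[A,T]=-2\Delta .
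\]
Induction then gives the equivalence for all even $s$.

The same argument applies to $A^*$, which equals $A-4T$ modulo $\D^1$. By \eqref{vN}, $A$ and $A^*$ have bounded imaginary powers, so the domains of their powers form complex interpolation scales. These scales agree at even integers and therefore coincide. This gives the duality. The identity $H^s_\alpha=\vr^\alpha H^s_0$ follows from the even case by interpolation and duality.

Multiplication by $\vr^{iy}$ has norm polynomial in $y$ on $H^s_0$. So the three lines theorem gives the interpolation inequalities. Compactness follows from Rellich's theorem and the gain of weight.

(b) For $T$ and for multiplication by symbols, use (a) at even integers, then duality and interpolation. For $X_i$, we have $\|Xf\|_0^2\le\la Af,f\ra\le C\|f\|_1^2$. Commuting with powers of $A$ gives $X_i:H^{2j+1}_\alpha\to H^{2j}_\alpha$. Duality and interpolation give the rest.

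(c) The pointwise bound is the Sobolev inequality on dyadic annuli, together with \eqref{fields}. For even $s\ge8$, one factor in each term of the Leibniz formula carries weight at most $s-4$ and can be bounded pointwise. Bilinear interpolation gives real $s\ge8$.

(d) We use a standard commutator expansion, as in \cite[App.~B]{CM}. Suppose that $Q_1=[A,Q]\in\vr^{-j}\D^{r+1}$, and put $Q_2=[A,Q_1]$. We show that $WQW^{-1}-Q$ has type $(r-1,j)$. The two cases needed are $(r,j)=(1,0)$ and $(2,1)$.

For $W=(1+\delta A)^{-1}$ the difference is $-\delta WQ_1$, and for $W=A$ it is $Q_1A^{-1}$. For $0<\theta<1$, the formula $A^{-\theta}=c_\theta\int_0^\infty t^{-\theta}(A+t)^{-1}dt$ gives
\[
[Q,A^{-\theta}]=\theta A^{-\theta-1}Q_1+c_\theta\int_0^\infty t^{-\theta}(A+t)^{-2}Q_2(A+t)^{-1}dt .
\]
For $0\le\kappa\le1$, $(A+t)^{-1}$ has type $(-2\kappa,0)$ with norm $O((1+t)^{\kappa-1})$. Distribute the total $\kappa=\theta+\frac32$ among the three resolvents. The integral then converges in type $(r-1-2\theta,j)$, which proves the claim for $W=A^{-\theta}$. Every power of $R$ is a product of such operators and copies of $A$.

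Conjugation by powers of $R$ clearly preserves types. For $W=(1+\delta A)^{-1}$, use $WEW^{-1}=WE+(\delta AW)(A^{-1}EA)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:M}]
(a) Let $e=\chi(\eta)e^{-\lambda|\eta-a|}$, with $\chi$ as in Section~\ref{se:fix}. On either side of $a$,
\[
|(N_m+z)e|\le C\big(|\lambda|+|\lambda|^2|\eta-a|\big)e^{-c|\lambda||\eta-a|},
\]
so the $L^2$ norm of $(N_m+z)e$ is $O(|\lambda|^{1/2})$. By \eqref{M}, $\|f_\pm\|^2\le C|M_\pm||\lambda|^{-2}$ on the support of $\chi$. Green's formula gives
\[
|M_\pm-\lambda|=\Big|\int_{I_\pm}f_\pm\,(N_m+z)e\;\omega\,d\eta\Big|\le C|M_\pm|^{1/2}|\lambda|^{-1/2}.
\]
Hence $M_\pm=\lambda+O(1)$. Also $\re M_\pm\ge c$ by \eqref{M} and $f_\pm(a)=1$. Since $|\arg\lambda|\le\pi/4$, it follows that $\re M_\pm\ge c|\lambda|$.

(b) For $m=0$, integrating the equation gives $M=z\int_{I_+}f_+\omega$. By \eqref{M}, $|z|\int_{I_+}|f_+|^2\omega\le|M|$. Since $\int_{I_+}\omega=1/(2a)$ and $f_+$ is not constant, the Cauchy--Schwarz inequality gives $|M/z|<1/(2a)$. By (a), $M/z\to0$ at infinity. So the inequality is uniform on $\re z\ge2$.

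(c) The number $M(2,m)$ is the minimum of the energy in \eqref{M} with $z=2$, among functions with $f(a)=1$. It is therefore strictly increasing in $|m|$, and it is at most $\re M(z,m)$. For $z=2$ and $m=1$ the solution is $f_+=a/\eta$, so $aM(2,1)=1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Lu} \textsc{Luckhaus, S.}: Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. \emph{Europ. J. Appl. Math.} {\bf 1}, 101--111 (1990)
\end{thebibliography}

\end{document}
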